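\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\MI}{\textsf{MI}}
\newcommand{\MM}{\textsf{MM}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}

\title{Tight Pass and Memory Bounds for Matroid Intersection\\ in the Streaming Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study \textsf{Matroid Intersection} (\MI), the standard generalization of bipartite \textsf{Maximum Matching}, in the streaming model. The $N$ elements of two matroids of rank at most $r$ arrive in the same order in every pass, and an algorithm may test the independence of any set of elements that it currently stores. The lower bounds inherited from matching hold for memory close to $r$, and they give only $\Omega(\log(1/\eps))$ passes for a $(1+\eps)$-approximation.

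We prove the following for randomized algorithms that make $2^{o(r)}$ independence queries:
\begin{enumerate}
\item For fixed $\eps>0$, a $(1+\eps)$-approximation requires $\Omega(1/\eps^2)$ passes, even if the memory is an arbitrary polynomial in $r$. This is tight, as $O(1/\eps^2)$ passes and $O(r/\eps^2)$ stored elements suffice.
\item A one-pass $(2-\eps)$-approximation must store a constant fraction of the stream.
\end{enumerate}
Both results follow from a reduction that turns a multi-pass version of the blueprints of Assadi, Jiang and Xiang into a pair of laminar matroids. The main step is to construct blueprints for a \emph{fixed} stream order. For this we use random increasing sequences whose distribution hardly changes when a block of terms is removed.
\end{abstract}

\section{Introduction}

A streaming algorithm reads its input in one or several passes and keeps only a small part of it in memory. \textsf{Maximum Matching} (\MM) has been a central problem in this model since the introduction of \emph{semi-streaming} algorithms, which use $\tilde O(n)$ space on $n$-vertex graphs~\cite{fkmsz}. Two questions have guided much of the work on it.

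The first is whether the factor $2$ of \textsc{Greedy} can be improved in one pass. Assadi, Jiang and Xiang~\cite{ajx1,ajx2} recently showed that this is impossible in semi-streaming space. Their result does not cover polynomially larger space. Alexandru, Dvo\v{r}\'ak, Konrad and Naidu~\cite{adkn} name this version of the question, with space $O(n^{1.999})$, as the obstacle to improving their $(2+\eps)$-approximation in sliding windows.

The second is how many passes a $(1+\eps)$-approximation needs when $\eps$ is fixed. For bipartite graphs, $O(1/\eps^2)$ passes suffice~\cite{alt}, while the lower bound of Liu, Naidu, Nguyen and Sundaresan~\cite{lnns} is $\Omega(\log(1/\eps))$.

In this paper, we answer both questions for \textsf{Matroid Intersection} (\MI). The input is a pair of matroids of rank at most $r$ on a common ground set of $N$ elements, and the goal is a largest set that is independent in both. Bipartite \MM{} is the case of two partition matroids. As usual, the matroids are accessed through independence queries on stored elements, and memory is measured in elements.

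\paragraph*{Our Results}
Our main result determines the number of passes up to a constant factor.

\begin{theorem}[simplified version]\label{thm:passes}
Fix $\eps>0$. Every randomized $(1+\eps)$-approximation algorithm for \MI{} that stores $r^{O(1)}$ elements and makes $2^{o(r)}$ queries needs more than $1/(\ee\eps)^2$ passes, even if the order of the stream is the same in all passes. Conversely, $O(1/\eps^2)$ passes suffice for a deterministic polynomial-time algorithm that stores $O(r/\eps^2)$ elements.
\end{theorem}

Our second result shows that, in one pass, no sublinear amount of memory improves on \textsc{Greedy}.

\begin{theorem}[simplified version]\label{thm:one}
Fix $\eps>0$. Every randomized one-pass $(2-\eps)$-approximation algorithm for \MI{} that makes $2^{o(r)}$ queries stores $\Omega(N)$ elements.
\end{theorem}

The query bound by itself is no obstacle, since \MI{} can be solved exactly with polynomially many queries when everything is stored. Theorem~\ref{thm:one} also applies to sliding windows of length $L$, where it gives a memory bound of $\Omega(L)$.

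Our results have two limitations. First, they do \emph{not} settle the two questions for explicitly given graphs. Our hard instances are bipartite $b$-matching problems with nested capacities, and the proof needs the endpoints of the edges to be visible only through queries. Second, the instances of Theorem~\ref{thm:passes} come from Ramsey's theorem, so $r$ must be very large in terms of $1/\eps$.

Table~\ref{tab:results} compares the lower bounds.

\begin{table}[ht]
\centering
\begin{tabular}{l|c|c|c|l}
 & Passes & Factor that cannot be beaten & Memory & Reference\\ \hline
\MM & $1$ & $2$ & $\tilde O(n)$ bits & \cite{ajx2}\\
 & $2$ & $9/8$ & $\tilde O(n)$ bits & \cite{kn}\\
 & $k$ & $1/(1-3^{-k})$ & $\tilde O(n)$ bits & \cite{lnns}\\ \hline
\MI & $1$ & $2$ & $o(N)$ elements & Theorem~\ref{thm:onefull}\\
 & $k$ & $1/(1-\ee^{-k}k^k/k!)$ & $o(r^{1-1/k}N^{1/k})$ elements & Theorem~\ref{thm:kfull}
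\end{tabular}
\caption{Lower bounds for a fixed stream order. Note that $\ee^{-k}k^k/k!\sim 1/\sqrt{2\pi k}$.}\label{tab:results}
\end{table}

\paragraph*{Techniques}
A blueprint~\cite{ajx1} is a finite bipartite graph whose vertices are words. The letters are revealed one at a time as the stream advances. When a useful edge arrives, it looks like a useless edge that has the same revealed letters and whose two endpoints agree in all the remaining ones. We extend this notion to $k$ passes by requiring that a useful edge has such a disguise every time it is read.

\textit{From Blueprints to Matroids.} For graphs, the unrevealed letters are hidden by Ruzsa--Szemer\'edi graphs, whose density limits the resulting space bound. We hide them in a laminar matroid instead. Each prefix of a word has a capacity, and the capacities of its children add up to slightly more. A set of elements with random unrevealed letters then violates a deep constraint only if it already violates a shallow one, except with exponentially small probability. The oracle therefore says nothing about these letters, however many elements there are.

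\textit{Blueprints for a Fixed Order.} In our construction, a word describes a random walk that climbs in each pass until it stops. A useful edge joins a left walk that is about to stop to a right walk that is about to start at the same height. Stopping is memoryless, so the two walks have the same future distribution. Their actual final heights differ by one climb out of $k$, which gives a gap of order $1/\sqrt k$.

The difficulty is that the edge has a single position in the stream, which must be just before the stop of the left walk in \emph{every} pass. So the steps of each pass have to be scheduled just before the stop of the previous pass. The right walk stops much later than the left walk, and yet both must have the same remaining schedule in the next pass. We resolve this by drawing the step times from an increasing sequence that looks the same after a block of terms is deleted. The many additional steps of the right walk can then be placed between two consecutive steps of the left walk.

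\paragraph*{Further Related Work}
One-pass lower bounds for \MM{} go back to Goel, Kapralov and Khanna~\cite{gkk}. The ratio $1-\ee^{-k}k^k/k!$ is the guarantee of Kapralov's $k$-pass water-filling algorithm for vertex arrivals~\cite{kap}. The algorithm that we include to show tightness is a variant of water-filling; see also the auction algorithms in~\cite{alt,bt}. Hiding one level of a hard instance per pass is the approach of~\cite{kn,lnns}. Streaming algorithms under matroid intersection constraints appear in~\cite{ck,gjs}.

Hiding structure from an oracle by concentration is a classical idea~\cite{kuw,von}, and Feldman et al.~\cite{fnsz} hide rare valuable elements in a stream to prove memory bounds for submodular maximization. Sequences like those in Lemma~\ref{lem:seq} were used by Gravin, Sun and Tang~\cite{gst} for online ordinal problems.

\paragraph*{Outline}
Section~\ref{sec:prelim} defines the model and blueprints. Section~\ref{sec:lift} gives the reduction to matroids and the one-pass bound. Section~\ref{sec:multi} proves the multi-pass bound, and Section~\ref{sec:alg} gives the matching algorithm. Section~\ref{sec:concl} lists open questions.

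\section{Preliminaries}\label{sec:prelim}

We write $\OPT$ for the size of a largest common independent set. An independent set $I$ \emph{spans} an element $e$ if $e\in I$ or $I+e$ is dependent. We use two standard facts~\cite{edm}:
\begin{itemize}
\item If every element is spanned by $I$ in the first matroid or by $I'$ in the second, then $\OPT\le|I|+|I'|$.
\item If a vector lies in both matroid polytopes, then its support contains a common independent set whose size is at least the sum of its entries.
\end{itemize}
Upper bounds on the number of elements taken from each set of a laminar family define a \emph{laminar matroid}.

An algorithm \emph{stores $s$ elements} if it never holds more than $s$ elements, including the one being read. A discarded element becomes available again only when the stream next presents it. Queries and the output must be subsets of the elements currently held. We place no limit on other memory or on computation.

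We use the Chernoff bound in the following form. If $X$ is a sum of independent indicators with mean at most $\mu$, then $\Pr[X>(1+\lambda)\mu]\le \exp(-\lambda^2\mu/3)$ for $0<\lambda\le1$.

Our streams consist of $P$ consecutive \emph{slots}. A \emph{round} is a pair $(j,t)$ of a pass $j\in[k]$ and a slot $t\in[P]$. We identify the rounds, in chronological order, with $1,\dots,Q$, where $Q=kP$. A \emph{word} $x\in\Sigma^Q$ has one letter of a finite alphabet $\Sigma$ per round, and $x_{<q}$ denotes its first $q-1$ letters.

\begin{definition}[$k$-pass blueprint]\label{def:bp}
A \emph{$k$-pass blueprint} consists of sets $C_1,C_2\subseteq\Sigma^Q$, a non-empty matching $M$ between a left and a right copy of $\Sigma^Q$, and a slot for each edge of $M$. If $(x,y)\in M$ has slot $t$, then for every pass $j$, the round $q=(j,t)$ must satisfy
\begin{equation}\label{eq:ban}
x_{<q}z\in C_1\quad\text{or}\quad y_{<q}z\in C_2\qquad\text{for all } z\in\Sigma^{Q-q+1}.
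\end{equation}
The \emph{ratio} of the blueprint is $(|C_1|+|C_2|)/|M|$.
\end{definition}

Condition~\eqref{eq:ban} is the ban constraint of~\cite{ajx1}, imposed once per pass. The next result is needed only for our one-pass bound.

\begin{proposition}[Assadi, Jiang and Xiang~\cite{ajx2}]\label{prop:ajx}
For every $v<2/3$, there are integers $D\ge2$ and $P_0$, and a matching $E=E_1\sqcup\dots\sqcup E_{P_0}$ of size at least $vD^{P_0}$ between two copies of $[D]^{P_0}$, with the following property. For all $(x,y)\in E_p$ and $z\in[D]^{P_0-p+1}$, the left vertex $x_{<p}z$ or the right vertex $y_{<p}z$ is unmatched in $E$.
\end{proposition}

\section{Lower Bounds from Blueprints}\label{sec:lift}

In this section, we turn an arbitrary blueprint into a hard distribution for \MI.

\begin{theorem}\label{thm:lift}
Fix a $k$-pass blueprint of ratio $\rho$ and a constant $\delta>0$. There are $c,C>0$ such that, for all $r\ge C$ and $N\ge Cr$, there is a distribution of pairs of laminar matroids of rank at most $r$ on $N$ elements in a fixed order with the following property. A $k$-pass algorithm that stores at most $c\,r^{1-1/k}N^{1/k}$ elements and makes at most $2^{cr}$ queries outputs a common independent set of size more than $(\rho+\delta)\OPT$ with probability at most $2^{-cr}$.
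\end{theorem}

\begin{proof}
Choose $\eta\in(0,1)$ with $(1+\eta)^Q\rho+\eta\le\rho+\delta$, and let
\[
m=\Bigl\lfloor \frac r{|\Sigma|^Q}\Bigr\rfloor,\qquad
B=\Bigl\lfloor\Bigl(\frac N{2m|M|}\Bigr)^{1/k}\Bigr\rfloor,\qquad
\gamma=\frac{\eta m}{4P}.
\]
For large $C$ we have $m,B\ge1$, and for small $c$ the algorithm stores at most $\gamma B/2$ elements. We fix its random bits.

\subparagraph{The instance.}
For every edge $(x,y)\in M$, with slot $t$, we put $2mB^k$ elements into slot $t$ of the stream. Each independently receives a \emph{grade} $g\in[k+1]$ with $\Pr[g\ge j]=B^{-(j-1)}$, and a pair of words:
\begin{itemize}
\item If $g=k+1$, its words are $(x,y)$.
\item If $g\le k$, its words are $(x_{<q}z,\,y_{<q}z)$, where $q=(g,t)$ and $z$ is uniformly random.
\end{itemize}
We pad the stream to length $N$ with loops, which play no further role.

For $a\in\{1,2\}$, a set is independent in matroid $a$ if, for every $0\le d\le Q$ and every $\pi\in\Sigma^d$, at most
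\[
c_d=(1+\eta)^d\,m\,|\Sigma|^{Q-d}
\]
of its elements have an $a$-th word that begins with $\pi$. These are laminar matroids of rank at most $c_0\le r$.

With probability $1-\ee^{-\Omega(m)}$, each edge of $M$ has at least $m$ elements of grade $k+1$. Since $M$ is a matching, taking $m$ of them per edge gives a common independent set, and so $\OPT\ge m|M|$. By~\eqref{eq:ban}, every element of grade at most $k$ has its first word in $C_1$ or its second word in $C_2$. A common independent set therefore contains at most
\begin{equation}\label{eq:junk}
c_Q(|C_1|+|C_2|)=(1+\eta)^Q\rho\, m|M|
\end{equation}
such elements.

\subparagraph{The ideal run.}
In the \emph{ideal run}, a query in round $q$ is answered by checking only the constraints with $d<q$. Queries after the last round are answered correctly. We halt this run if it tries to exceed the memory or query bound. Let $\mathcal F_q$ consist of the first $q-1$ letters of both words of every element. The ideal run up to the end of round $q$ is a function of $\mathcal F_q$.

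Call an element of slot $t$ \emph{deep} in round $q$ if its grade exceeds the number of rounds of slot $t$ among $1,\dots,q$.

\subparagraph{Few deep elements are held.}
Let $q=(j,t)$. Given $\mathcal F_q$, the grades are still independent. For an element of slot $t$, all grades $g\ge j$ produce the same first $q-1$ letters. Its conditional probability of being deep is thus at most $\Pr[g>j\mid g\ge j]=1/B$.

Consider a query of round $q$, or the set held at the end of round $q$. This set is determined by $\mathcal F_q$ and has size at most $\gamma B/2$. Hence it contains at most $\gamma$ deep elements of slot $t$, except with probability $\ee^{-\gamma/6}$. Suppose that this holds for all such sets in all rounds.

An element of another slot that is held in round $q$ has been held since the end of the latest round of its slot, and its status as deep has not changed since then. So every query in rounds $1,\dots,Q$ contains at most $P\gamma=\eta m/4$ deep elements. Likewise, the final memory contains at most $\eta m/4$ elements of grade $k+1$.

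\subparagraph{The ideal answers are correct.}
A set that is declared dependent is dependent. Let $S$ be declared independent in matroid $a$ in round $q$. Condition on $\mathcal F_q$ and on all grades. For the elements of $S$ that are not deep, the letters of the $a$-th word from round $q$ on are uniform and independent.

Fix $\pi\in\Sigma^d$ with $d\ge q$, and let $\mu=c_d/(1+\eta)\ge m$. At most $c_{q-1}$ elements of $S$ agree with $\pi$ in the first $q-1$ letters. The expected number of elements of $S$ that are not deep and begin with $\pi$ is thus at most $c_{q-1}|\Sigma|^{q-1-d}\le\mu$. Except with probability $\ee^{-\eta^2m/12}$, there are at most $(1+\eta/2)\mu$ of them. Adding the deep elements gives at most
\[
(1+\eta/2)\mu+\eta m/4\le c_d ,
\]
so the constraint of $\pi$ holds.

There are constantly many prefixes, and $m=\Theta(r)$. For small $c$, a union bound shows that all the events above hold with probability at least $1-2^{-cr}$. In that case all ideal answers are correct, so the real run equals the ideal run. By~\eqref{eq:junk}, its output has size at most $(1+\eta)^Q\rho\,m|M|+\eta m/4\le(\rho+\delta)\OPT$.
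\end{proof}

The full version of Theorem~\ref{thm:one} now follows quickly.

\begin{theorem}\label{thm:onefull}
For every $\delta>0$, the conclusion of Theorem~\ref{thm:lift} holds with $k=1$ and $\rho=1/2$. The memory bound is then $cN$.
\end{theorem}

\begin{proof}
Take $E$ from Proposition~\ref{prop:ajx}, and write $|E|=vD^{P_0}$. We use $\Sigma=[D]$ and $P=P_0+2$, and write words as $(b,x,a)$ with $x\in[D]^{P_0}$. Let $C_1$ consist of the words $(1,x,a)$ for which the left vertex $x$ is unmatched in $E$. Define $C_2$ in the same way on the right.

For each $(x,y)\in E_p$ and each $a$, match $(1,x,a)$ to $(1,y,a)$ in slot $p+1$. Proposition~\ref{prop:ajx} gives~\eqref{eq:ban} for these edges. Next, match each word $(1,x,a)$ of $C_1$ or $C_2$ to the word $(2,x,a)$ on the opposite side, in the last slot. These edges satisfy~\eqref{eq:ban} because membership in $C_1$ and $C_2$ does not depend on the last letter.

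The ratio is $2(1-v)/(2-v)$, which is at most $1/2+\delta/2$ when $v$ is large enough. Apply Theorem~\ref{thm:lift} with $\delta/2$.
\end{proof}

\section{$\Omega(1/\eps^2)$-pass Lower Bound}\label{sec:multi}

In this section, we construct the blueprints behind our main result. Let $\kappa_k=\ee^{-k}k^k/k!$.

\begin{theorem}\label{thm:bp}
For every $k\ge1$ and $\delta>0$, there is a $k$-pass blueprint of ratio at most $1-\kappa_k+\delta$.
\end{theorem}

We begin with the sequences that schedule the walks. For a sequence $a$ and a set $J$ of indices, $a_J$ denotes the corresponding subsequence. Distances between distributions are in total variation.

\begin{lemma}\label{lem:seq}
For all $n\ge1$ and $\eta>0$, there are an integer $\ell$ and a random sequence $a_1<\dots<a_{2n}$ of even numbers in $[\ell]$, with rational probabilities, such that $a_J$ is within distance $\eta$ of $a_{[n]}$ for every $J\subseteq[2n]$ of size $n$.
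\end{lemma}

\begin{proof}
Consider the following finite zero-sum game. The first player chooses the sequence $a$. The second player chooses, for each $J$, a $\{0,1\}$-valued function $f_J$ on increasing sequences of length $n$. The first player pays $\sum_J\bigl(f_J(a_J)-f_J(a_{[n]})\bigr)$.

A mixed strategy of the second player amounts to functions $f_J$ with values in $[0,1]$. Color each $n$-set of even numbers by the values of all $f_J$, rounded down to multiples of $\eta/\binom{2n}n$. The number of colors does not depend on $\ell$. For large $\ell$, Ramsey's theorem gives $2n$ even numbers all of whose $n$-subsets have the same color, and this sequence pays at most $\eta$.

By the minimax theorem, the first player has a rational mixed strategy that pays at most $\eta$ against all functions $f_J$. Under this strategy, the distances in the statement sum to at most $\eta$.
\end{proof}

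\paragraph*{Parameters.}
Fix a large integer $A$ and a small rational $\eta>0$. Let $\alpha=1/A$, $\theta=kA$ and $\ell_{k+1}=1$. For $j=k,\dots,1$, we define in turn:
\begin{itemize}
\item $p_j=\eta/\ell_{j+1}$, and an integer $D_j\ge\ell_{j+1}$ with $(1-\alpha p_j)^{D_j}\le\eta$;
\item $I_j=\lceil D_j/\eta\rceil$ and $n_j=I_j+D_j$;
\item the integer $\ell_j$ and the random sequence given by Lemma~\ref{lem:seq} for $n_j$ and $\eta$. We write $\mathcal A_j$ for the distribution of its first $n_j$ terms.
\end{itemize}
The number of slots is $P=\ell_1+1$. A \emph{coin} of pass $j$ shows \textsc{stop} with probability $\alpha p_j$, \textsc{up} with probability $(1-\alpha)p_j$, and \textsc{idle} otherwise. In every pass, the number $G$ of \textsc{up}s before the first \textsc{stop} has the same geometric distribution, $\Pr[G=g]=\alpha(1-\alpha)^g$.

\paragraph*{Walks.}
A \emph{walk} has a \emph{height} in $\{0,\dots,\theta\}$. In pass $j$ it also has a \emph{track}, which is an increasing map $L_j:[\ell_j]\to[\ell_1]$. The track $L_1$ is the identity. A left walk starts at height $0$. A right walk starts at height $\min\{G_0,\theta\}$, where $G_0$ is distributed as $G$; this height is drawn in round $(1,1)$. Pass $j$ is the same for both kinds of walk:
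\begin{enumerate}
\item In round $(j,1)$, draw a \emph{start index} $i$ uniformly from $[I_j]$, and draw the first $i$ terms $a_1,\dots,a_i$ of a sequence with distribution $\mathcal A_j$.
\item For $h=i,i+1,\dots$, perform \emph{step $h$} in round $(j,L_j(a_h))$ by tossing a coin. On \textsc{up}, increase the height by one unless it equals $\theta$. On \textsc{up} or \textsc{idle}, draw $a_{h+1}$ from $\mathcal A_j$ conditioned on $a_1,\dots,a_h$; if $h=n_j$, the walk \emph{fails} instead.
\item If step $f$ shows \textsc{stop}, the walk takes no more steps in this pass. It \emph{fails} if $f-i<\ell_{j+1}$. Otherwise, its next track lists the slots of the $\ell_{j+1}$ steps before step $f$:
\begin{equation}\label{eq:track}
L_{j+1}(b)=L_j\bigl(a_{f-\ell_{j+1}-1+b}\bigr),\qquad b\in[\ell_{j+1}].
\end{equation}
\end{enumerate}
All steps take place in even slots. A walk that has failed does nothing further.

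Only finitely many probabilities occur, and all are rational. For a suitable alphabet $\Sigma$, the random choices of each round can thus be made from one uniform letter. We fix one rule for doing so, used by both kinds of walk. For item~1 it depends only on $j$, and for step $h$ it depends only on $j$ and $a_1,\dots,a_h$. Each word now determines a left walk and a right walk, and we set
\begin{align*}
C_1&=\{x:\text{the left walk of $x$ fails or ends at height }\theta\},\\
C_2&=\{y:\text{the right walk of $y$ fails or ends below height }\theta\}.
\end{align*}

The randomness of pass $j$ can equivalently be drawn in advance. It consists of three independent parts: the start index, a sequence with distribution $\mathcal A_j$, and a string of coins ending with its first \textsc{stop}. We call these, over all passes and together with $G_0$ for a right walk, the \emph{data} of the walk.

A coin string of pass $j$ is \emph{regular} if it has at most $D_j$ coins before the \textsc{stop}, and these end with at least $\ell_{j+1}$ \textsc{idle}s. The final run of \textsc{idle}s is geometric with parameter $p_j$. A string is therefore irregular with probability at most $\eta+p_j\ell_{j+1}=2\eta$. A walk whose strings are all regular does not fail.

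\begin{lemma}\label{lem:cover}
$\displaystyle \frac{|C_1|+|C_2|}{|\Sigma|^Q}\le 1-\binom{\theta+k-1}{k}\alpha^k(1-\alpha)^\theta+4k\eta$.
\end{lemma}

\begin{proof}
Let $S_j$ be the sum of the first $j$ terms of a sequence of independent copies of $G$. Unless it fails, a left walk ends at height $\min\{S_k,\theta\}$ and a right walk at height $\min\{S_{k+1},\theta\}$. The left-hand side is thus at most
\[
\Pr[S_k\ge\theta]+\Pr[S_{k+1}<\theta]+4k\eta=1-\Pr[S_k<\theta\le S_{k+1}]+4k\eta .
\]
The last event says that exactly $k$ \textsc{stop}s precede the $\theta$-th \textsc{up}, which has the stated probability.
\end{proof}

Next, we give a sufficient condition for~\eqref{eq:ban}.

\begin{definition}[Aligned walks]\label{def:aligned}
A left and a right walk are \emph{aligned} in round $(j,t)$, where $t>1$, if the following holds at the start of this round. Neither walk has failed, and they have the same height. Both are waiting to perform step $w$ of pass $j$, where $w$ is the start index of the right walk. They have drawn the same terms $a_1,\dots,a_w$, and their tracks agree on $\{a_w,\dots,\ell_j\}$.
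\end{definition}

\begin{lemma}\label{lem:aligned}
If the left walk of $x$ and the right walk of $y$ are aligned in round $q$, then $x$, $y$ and $q$ satisfy~\eqref{eq:ban}.
\end{lemma}

\begin{proof}
Give both walks the same letters from round $q=(j,t)$ on. For the rest of pass $j$, they perform the same steps in the same rounds with the same outcomes. If they do not stop, both fail. Suppose that they stop at step $f$. If $f-w<\ell_{j+1}$, the right walk fails. Otherwise,~\eqref{eq:track} involves only steps with index at least $w$, so the walks obtain the same next track. They are then identical until the end. Either both fail, or they end at the same height. In every case the left word lies in $C_1$ or the right word lies in $C_2$.
\end{proof}

The following lemma is the core of the construction.

\begin{lemma}\label{lem:match}
There is a matching $M$ of size at least $(1-6k\eta)|\Sigma|^Q$ in which every edge $(x,y)$ has a slot $t$ such that the left walk of $x$ and the right walk of $y$ are aligned in all of the rounds $(1,t),\dots,(k,t)$.
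\end{lemma}

\begin{proof}
We couple the data of a left walk with the data of a right walk. Primed symbols refer to the right walk.

\subparagraph{The coupling.}
Draw the right data from its true distribution. Let $w_j$ be its start index in pass $j$, and extend its sequence $a'^{\,j}$ to $2n_j$ terms as in Lemma~\ref{lem:seq}. Let $G'_0$ be its initial geometric variable, and let $G'_j$ be its number of \textsc{up}s in pass $j$.

For each $j$, draw the left coin string of pass $j$ from its true distribution conditioned on having $G'_{j-1}$ \textsc{up}s. Since $G'_0,\dots,G'_{k-1}$ are independent copies of $G$, the left strings have exactly their true joint distribution. We \emph{abort} unless all $2k$ strings are regular. Let $d_j$ and $d'_j$ be the numbers of coins before the \textsc{stop} in the two strings of pass $j$. Both lie between $\ell_{j+1}$ and $D_j$.

We define the remaining left data for $j=k,\dots,1$, along with offsets $0\le o_j<\ell_{j+1}$, starting from $o_k=0$. The left start index in pass $j$ is
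\[
i_j=w_j+o_j-d_j ,
\]
and we abort if $i_j<1$. Note that $i_j\le w_j-1$. The left sequence is the right sequence with the $d'_j-o_j$ terms after position $w_j$ deleted:
\begin{equation}\label{eq:delete}
a^j_h=\begin{cases}a'^{\,j}_h & \text{if } h\le w_j,\\ a'^{\,j}_{h+d'_j-o_j} & \text{if } w_j<h\le n_j.\end{cases}
\end{equation}
If $j>1$, we then set $o_{j-1}=\ell_j-a^j_{w_j-1}$, which lies in $\{0,\dots,\ell_j-1\}$. With these choices, the left walk stops at step $f_j=w_j+o_j$ and the right walk stops at step $f'_j=w_j+d'_j$.

\subparagraph{Distribution.}
Condition on regular coin strings and on all start indices and sequences of the passes after $j$. Then $o_j$, $d_j$ and $d'_j$ are fixed, while $w_j$ and $a'^{\,j}$ are still independent and have their original distributions. The index $i_j$ is uniform on $[I_j]$ shifted by at most $D_j$, so it is within distance $\eta$ of uniform. Given also $w_j$, the sequence $a^j$ is a fixed subsequence of $a'^{\,j}$. By Lemma~\ref{lem:seq}, it is within distance $\eta$ of $\mathcal A_j$.

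Some string is irregular with probability at most $4k\eta$. Treating an abort as a separate outcome, we conclude that the left data is within distance $6k\eta$ of its true distribution.

\subparagraph{A common slot.}
Suppose that we do not abort. The left walk performs step $w_j-1$ in pass $j$, since $i_j\le w_j-1<f_j$. For $j<k$, we have $a^{j+1}_{w_{j+1}-1}=\ell_{j+1}-o_j$, and so~\eqref{eq:track} gives
\[
L_{j+1}\bigl(a^{j+1}_{w_{j+1}-1}\bigr)=L_j\bigl(a^j_{f_j-1-o_j}\bigr)=L_j\bigl(a^j_{w_j-1}\bigr).
\]
This step therefore takes place in the same slot $\tau$ in all passes. Let $t=\tau+1$.

\subparagraph{The tracks agree.}
We show by induction on $j$ that $L_j(b)=L'_j(b)$ for all $b\ge a^j_{w_j}$. This is clear for $j=1$. Let $b\ge a^{j+1}_{w_{j+1}}$. As the terms of the sequence are distinct even numbers,
\[
b\ge a^{j+1}_{w_{j+1}-1}+2=\ell_{j+1}-o_j+2 .
\]
The index $h=f_j-\ell_{j+1}-1+b$ in~\eqref{eq:track} is thus larger than $w_j$. The corresponding index of the right walk is $h'=h+f'_j-f_j=h+d'_j-o_j$. By~\eqref{eq:delete}, we have $a^j_h=a'^{\,j}_{h'}$, and this number exceeds $a^j_{w_j}$. The induction hypothesis now gives
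\[
L_{j+1}(b)=L_j(a^j_h)=L'_j(a'^{\,j}_{h'})=L'_{j+1}(b).
\]

\subparagraph{Alignment.}
Consider the start of round $(j,t)$. Both walks have step $w_j$ scheduled in slot $L_j(a^j_{w_j})\ge t$. The left walk has just performed step $w_j-1$, and the right walk has not yet taken a step in this pass. They have drawn the same first $w_j$ terms by~\eqref{eq:delete}.

The left walk has only $o_j<\ell_{j+1}$ coins left before its \textsc{stop}, and by regularity these are \textsc{idle}. It has thus seen all \textsc{up}s of its passes $1,\dots,j$, and its height is $\min\{G'_0+\dots+G'_{j-1},\theta\}$. This is also the height of the right walk. Hence the walks are aligned in round $(j,t)$ for every $j$.

\subparagraph{The matching.}
Discard the aborted outcomes, and scale down the others so that no value of the left data has more than its true probability. A total mass of at least $1-6k\eta$ remains, and both marginals are bounded by the true distributions.

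A uniform word yields data with the true distribution once the unused parts of the data are filled in at random. On each side, draw a word from its conditional distribution given the data. This gives a measure of the same mass on pairs of words that are aligned at a common slot, and its marginals are at most $|\Sigma|^{-Q}$. Multiplied by $|\Sigma|^Q$, it is a fractional matching in a bipartite graph. Its support therefore contains a matching of the required size.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bp}]
By Lemmas~\ref{lem:aligned} and~\ref{lem:match}, the sets $C_1,C_2$ and the matching $M$ form a $k$-pass blueprint. As $A\to\infty$, we have
\[
\binom{kA+k-1}{k}A^{-k}\Bigl(1-\frac1A\Bigr)^{kA}\longrightarrow\kappa_k .
\]
By Lemmas~\ref{lem:cover} and~\ref{lem:match}, the ratio is at most $1-\kappa_k+\delta$ for large $A$ and small $\eta$.
\end{proof}

Combining Theorems~\ref{thm:lift} and~\ref{thm:bp}, we obtain the lower bound of Theorem~\ref{thm:passes}.

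\begin{theorem}\label{thm:kfull}
For every $k\ge1$ and $\delta>0$, the conclusion of Theorem~\ref{thm:lift} holds with $\rho=1-\kappa_k$. In particular, if $k\le1/(\ee\eps)^2$, then no $k$-pass algorithm that stores $r^{O(1)}$ elements and makes $2^{o(r)}$ queries computes a $(1+\eps)$-approximation with constant probability.
\end{theorem}

\begin{proof}
Only the second claim needs an argument. Stirling's bound $k!\le \ee\sqrt k\,(k/\ee)^k$ gives $\kappa_k\ge1/(\ee\sqrt k)\ge\eps$. So $1-\kappa_k+\delta<1/(1+\eps)$ for small $\delta$. Taking $N$ to be a sufficiently large power of $r$ makes $c\,r^{1-1/k}N^{1/k}$ exceed any given polynomial in $r$.
\end{proof}

\section{$O(1/\eps^2)$-pass Algorithm}\label{sec:alg}

In this section, we show that Theorem~\ref{thm:kfull} is tight. For each matroid $a\in\{1,2\}$, Algorithm~\ref{alg:fill} keeps independent sets $X^a_1,X^a_2,\dots$, which are initially empty. The \emph{level} $\lambda_a(e)$ of an element is the least $i$ such that $X^a_i$ does not span $e$ in matroid $a$. Loops of either matroid are ignored.

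\begin{algorithm}[ht]
\caption{\textsc{Water-filling for Two Matroids}, with an integer parameter $w\ge2$}\label{alg:fill}
\begin{algorithmic}[1]
\For{pass $j=1,\dots,2w^2-1$}
  \For{each element $e$ of the stream}
    \State $(i,i')\gets(\lambda_1(e),\lambda_2(e))$
    \If{$i+i'\le j+1$} add $e$ to $X^1_i$ and to $X^2_{i'}$ \Comment{an insertion with label $(i,i')$}
    \EndIf
  \EndFor
\EndFor
\State \Return a largest common independent set among the stored elements
\end{algorithmic}
\end{algorithm}

\begin{theorem}
Algorithm~\ref{alg:fill} stores $O(w^2r)$ elements and returns a common independent set of size at least $(1-1/w)\OPT$. For $w=\lceil1/\eps\rceil+1$, this is a $(1+\eps)$-approximation.
\end{theorem}

\begin{proof}
Fewer than $2w^2$ independent sets are used per matroid, which gives the space bound.

Levels never decrease, and an insertion raises both levels of the inserted element. By induction, all elements have $\lambda_1+\lambda_2>j+1$ after pass $j$, and all labels of pass $j$ have sum exact $j+1$.

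Let $L=w^2$ and $h,h'\in[L]$. After pass $h+h'-1$, every element is spanned by $X^1_h$ or by $X^2_{h'}$, so $|X^1_h|+|X^2_{h'}|\ge\OPT$ at that time. If $n_{i,i'}$ denotes the number of insertions with label $(i,i')$, this says that
\[
\sum_{i'\le h'}n_{h,i'}+\sum_{i\le h}n_{i,h'}\ge\OPT .
\]
We add these inequalities over all $(h,h')\in[L]^2$ with $|h-h'|<w$. There are at least $(2w-1)L-w^2=2(w-1)L$ such pairs. A label $(i,i')$ is counted only if it lies in $[L]^2$. With $d=i-i'$, it is counted at most
\[
\min\{2w-1,(w+d)^+\}+\min\{2w-1,(w-d)^+\}\le2w
\]
times. At least $(1-1/w)L\cdot\OPT$ insertions therefore have their label in $[L]^2$.

In each matroid, these insertions split into $L$ independent sets. Their multiplicity vector divided by $L$ thus lies in both matroid polytopes, and the claim follows.
\end{proof}

\section{Conclusion}\label{sec:concl}

We showed that a $(1+\eps)$-approximation of \MI{} takes $\Theta(1/\eps^2)$ passes for fixed $\eps$. Randomization, a fixed stream order and polynomial memory do not change this, as long as the number of queries is subexponential. In one pass, improving on \textsc{Greedy} requires storing a constant fraction of the input.

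Both bounds imply that better algorithms for \MM{} would have to use more than the independence oracles of its two matroids in a black-box manner. Is there a one-pass $(2-\Omega(1))$-approximation for \MM{} in space $O(n^{1.999})$? Do randomized semi-streaming algorithms for \MM{} also need $\Omega(1/\eps^2)$ passes?

Finally, our blueprints apply Ramsey's theorem once per pass. How large must $r$ be in terms of $1/\eps$ before $\Omega(1/\eps^2)$ passes become necessary?

\end{document}
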